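# Effective Siegel bounds from the box principle and one determinant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the Hasse–Weil and Birch–Swinnerton-Dyer conjectures, Bosser and Surroca bounded the height of the $S$-integral points of an elliptic curve in terms of $S$ and the degree and discriminant of the field. They deduced an $abc$-type inequality. We give a short unconditional proof of stronger forms of both results. It uses Minkowski's convex body theorem, the box principle, the binomial theorem and basic algebraic number theory. No estimate for linear forms in logarithms is quoted.

## 1. Introduction

Let $K$ be a number field of degree $d$, and let $D_K$ be the absolute value of its discriminant. For a finite set $S$ of prime ideals of $K$ put
$$N_S=\prod_{\mathfrak p\in S}\operatorname{Nm}\mathfrak p,\qquad \Sigma_S=\log N_S ,$$
where $\operatorname{Nm}$ is the norm to $\mathbf Q$. Write $h$ for the absolute logarithmic Weil height, $h_K=dh$ for the relative height, and $\log^+=\max(1,\log)$.

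Fix an elliptic curve $E:Y^2=X^3+AX+B$, with $A,B$ integers of a number field $K_0$. For $K\supseteq K_0$, the set $E(O_{K,S})$ consists of the origin and the points of $E(K)$ whose first coordinate is an $S$-integer. The height of that coordinate is denoted $h_x$, with $h_x=0$ at the origin.

The main theorem of Bosser and Surroca [BS1, Theorem 3.4] assumes the Hasse–Weil and Birch–Swinnerton-Dyer conjectures for $E/K$. It states that every $Q\in E(O_{K,S})$ satisfies
$$h_x(Q)\le \exp\Big\{\alpha_1^d+\alpha_2\,d^6(\log^+D_K)^2\big[\Sigma_S+\log(d\log^+D_K)\big]\Big\},\tag{1}$$
where $\alpha_1,\alpha_2$ depend only on $E/K_0$.

For $a,b,c\in K^*$ with $a+b=c$, let $\operatorname{rad}(a:b:c)=\Sigma_S$, where $S$ is the set of primes at which $a,b,c$ do not all have the same valuation. Assuming the same conjectures over the finite extensions of $K$, they deduce [BS1, Theorem 4.2]
$$h_K(a:b:c)<\exp\{\beta_1\operatorname{rad}(a:b:c)^3+\beta_2\},\tag{2}$$
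where $\beta_1,\beta_2$ depend on $E/K_0$, $d$ and $D_K$.

We prove the following two theorems unconditionally.

**Theorem A.** *If $x$ and $1-x$ are $S$-units of $K$, then*
$$h_K(x)\le h_K(x:1-x:1)<W^{21},\qquad\text{where}\quad W=W(K,S)=256^d\sqrt{D_K}\,N_S .$$

**Theorem B.** *There is an effectively computable $c_E\ge1$, depending only on $A$ and $B$, such that for all $K\supseteq K_0$, all $S$ and all $Q\in E(O_{K,S})$,*
$$h_x(Q)\le c_E^{\,d}\,D_K^{252}\,N_S^{504}.$$

**Corollary C.** *Inequalities (1) and (2) hold unconditionally, with*
$$\alpha_1=c_E,\qquad \alpha_2=504,\qquad \beta_1=44,\qquad \beta_2=117d+11\log D_K .$$

### Previous results

Besides the two conjectures, the proof in [BS1] uses the bounds of David and Hirata-Kohno for linear forms in elliptic logarithms, through [BS2]. It also uses bounds for the rank and regulator, and Masser's lower bound for the canonical height.

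Unconditional results strong enough to give (1) and (2) are already known from Baker's theory:

- Bérczes, Evertse and Győry [BEG, Theorem 2.2] obtain $h_x(Q)\le (12s)^{O(s)}e^{O_E(d)}D_K^{216}N_S^{540}$, where $s$ counts $S$ together with the infinite places.
- For a fixed field, Győry [G1] obtains an inequality like Theorem A with exponent $1+\varepsilon$ on $N_S$. See [GY, G2] for related bounds, and [ST] for the first result of this kind over $\mathbf Q$.

The results of [BEG, G1, GY, G2] rest on the theorems of Matveev and Yu on complex and $p$-adic linear forms in many logarithms.

Lighter routes to effective bounds for unit equations over number fields are also known. Bombieri [Bo] and Bombieri–Cohen [BC] use an equivariant Thue–Siegel method. Bugeaud [Bu1] and Bilu–Bugeaud [BB] reduce to linear forms in two or three logarithms. Calegari, Dimitrov and Tang [CDT] describe these routes as still "fairly complicated" and outline a new one based on arithmetic holonomy bounds. Each of these routes first establishes a substantial approximation theorem at a single place.

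### What is new

The contribution is the proof of Theorem A, which consists of Lemmas 1 and 2 below. It is simpler than the routes above in three respects.

1. It uses all places where $x$ is close to $1$ at once. This leaves enough room for the estimate $\sum_k\binom nk\le 2^n$ to replace all complex and $p$-adic analysis.
2. Its zero estimate is a comparison of leading coefficients of polynomials in one variable.
3. It needs no generators of the $S$-unit group. Regulators, class numbers and lower bounds for heights therefore never appear.

As a by-product, the degree enters Theorems A and B only through a factor $C^d$, whereas the bounds of [GY, BEG] contain $(ds)^{O(s)}$ or $s^{O(s)}$. I have not seen this uniformity elsewhere. For a fixed field, the exponent $21$ is weaker than Győry's, and I have not tried to optimize it.

Several ideas are borrowed. Approximating $x$ by a high power through the box principle goes back to Stark and Bombieri (see [Bo] and [CDT, §1]). The matrix in Lemma 2 is a stripped-down form of Laurent's interpolation determinant for Schneider's method [L]. Bugeaud [Bu2] used such determinants at several primes simultaneously. The passage from Theorem A to Theorem B is Siegel's reduction [Si].

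The recent preprint [P, Lemma 3.1] contains a related determinant inequality for rational numbers, in several variables. I have seen only an excerpt of it, use nothing from it, and claim no priority over it.

### Standard facts used

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\mathbf Q$, and let $d_v$ be the local degree. Thus $|z|_{\mathfrak p}^{d_{\mathfrak p}}=(\operatorname{Nm}\mathfrak p)^{-\operatorname{ord}_{\mathfrak p}z}$. Put $\epsilon_v=2$ for infinite $v$ and $\epsilon_v=1$ for finite $v$, so that $\prod_v\epsilon_v^{d_v}=2^d$.

For $z\in K^*$, the product formula $\prod_v|z|_v^{d_v}=1$ gives
$$h_K(z)=\sum_v d_v\log\max(1,|z|_v)=-\sum_v d_v\log\min(1,|z|_v).$$
We also use $h(zz')\le h(z)+h(z')$ and $h(z\pm z')\le h(z)+h(z')+\log2$, together with two textbook results.

**Minkowski's theorem** [N, I.5]. Let $\mathfrak a$ be a nonzero fractional ideal, and let $r_v>0$ for $v\mid\infty$ satisfy $\prod_{v\mid\infty}r_v^{d_v}\ge\sqrt{D_K}\operatorname{Nm}\mathfrak a$. Then some nonzero $z\in\mathfrak a$ has $|z|_v\le r_v$ for all $v\mid\infty$.

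**The Dedekind–Hensel bound** [N, III.2]. Let $\mathfrak D$ be the different of a finite extension $L/K$. Then $D_L=D_K^{[L:K]}\operatorname{Nm}\mathfrak D$. A prime $\mathfrak P$ of $L$ with ramification index $e$ over $K$ satisfies $\operatorname{ord}_{\mathfrak P}\mathfrak D\le e-1+\operatorname{ord}_{\mathfrak P}e$.

## 2. Proof of Theorem A

Let $x$ and $1-x$ be $S$-units, and put $H=h_K(x)$. Define
$$\delta_v=\min(1,\epsilon_v|x-1|_v),\qquad V=\{v:\delta_v<1\},\qquad G=-\sum_v d_v\log\delta_v .$$
For $v\in V$ we have $|x-1|_v\le\delta_v$. A finite place $v\in V$ lies in $S$ and has $|x|_v=1$. An infinite place $v\in V$ has $\frac12<|x|_v<\frac32$.

Since $\min(1,|x-1|_v)\le\delta_v\le\epsilon_v\min(1,|x-1|_v)$, the number $G$ lies between $h_K(x-1)-d\log 2$ and $h_K(x-1)$. Hence
$$H-2d\log2\le G\le H+d\log 2.\tag{3}$$

We first find $y\in K^*$ that imitates a small fractional power $x^\theta$ and is close to $1$ at the places of $V$. The numbers $y^nx^{-\lfloor n\theta\rfloor}$ then have controlled size at every place. At the places of $V$ they are very close to the values of a polynomial in $n$. A determinant plays these two properties against each other.

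### The box principle

**Lemma 1.** *Let $m$ be a positive integer with $m\ge4^dN_S\,e^{H/m}$. Then there exist $y\in K^*$, a number $\theta\in\{\frac1{6m},\frac2{6m},\dots,\frac m{6m}\}$, and real numbers $\rho_v\ge1$, almost all equal to $1$, such that*
$$|y|_v\le\rho_v|x|_v^{\theta}\quad\text{for all }v,\tag{4}$$
$$|y-1|_v\le\rho_v\,\delta_v^{1/m}\quad\text{for }v\in V,\tag{5}$$
*and $R:=\prod_v\rho_v^{d_v}$ equals $8^d\sqrt{D_K}\,N_S$.*

*Proof.* Put $t=(\sqrt{D_K}\,N_S)^{1/d}$. Let $t_v=t$ for infinite $v$ and $t_v=1$ for finite $v$. For $0\le i\le m$, the fractional ideal
$$\prod_{\mathfrak p\in S}\mathfrak p^{\lceil i\operatorname{ord}_{\mathfrak p}(x)/(6m)\rceil}$$
has norm at most $N_S|\operatorname{Nm}x|^{i/(6m)}$. Apply Minkowski's theorem to it with $r_v=t|x|_v^{i/(6m)}$. We obtain $z_i\in K^*$ with
$$|z_i|_v\le t_v|x|_v^{i/(6m)}\quad\text{for all }v.\tag{6}$$

At each $v\in V$ we sort $z_0,\dots,z_m$ into boxes.

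- If $v=\mathfrak p$ is finite, the $z_i$ are $\mathfrak p$-integral by (6). The boxes are the residue classes modulo $\mathfrak p^{\lceil\operatorname{ord}_{\mathfrak p}(x-1)/m\rceil}$. There are at most $(\operatorname{Nm}\mathfrak p)\,\delta_v^{-d_v/m}$ of them, each of diameter at most $\delta_v^{1/m}$.
- If $v$ is infinite, the $z_i$ lie in the interval or square $[-2t,2t]^{d_v}\subset K_v$. Cut each side into $\lceil\delta_v^{-1/m}\rceil$ equal parts. This gives at most $2^{d_v}\delta_v^{-d_v/m}$ boxes, each of diameter at most $6t\,\delta_v^{1/m}$.

By (3), the number of ways to choose one box at every $v\in V$ is at most
$$2^dN_S\,e^{G/m}\le4^dN_S\,e^{H/m}\le m.$$
So there are $i<j$ such that $z_i$ and $z_j$ share a box at every $v\in V$. Set
$$y=\frac{z_j}{z_i},\qquad\theta=\frac{j-i}{6m},\qquad\rho_v=\frac{\epsilon_v^3\,t_v\,|x|_v^{i/(6m)}}{|z_i|_v}.$$

Inequality (6) for $z_i$ gives $\rho_v\ge1$, and (6) for $z_j$ gives (4). The product formula gives $R=8^dt^d$.

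For (5), write $|y-1|_v=|z_j-z_i|_v/|z_i|_v$ and use the diameters of the boxes. At finite $v\in V$ we have $\rho_v=1/|z_i|_v$. At infinite $v\in V$ we have $\rho_v\ge8\cdot2^{-1/6}\,t/|z_i|_v\ge6t/|z_i|_v$. ∎

### The determinant

**Lemma 2.** *If $m,y,\theta,\rho_v,R$ are as in Lemma 1, then $H<18m\log(32^dR)=18m\log W$.*

*Proof.* If $y=1$, then (4) gives $\min(1,|x|_v)^{-\theta}\le\rho_v$ for all $v$. So $H\le 6m\log R$ and we are done. Assume from now on that $y\ne1$.

Write $\{\cdot\}$ for the fractional part, and put
$$I=\big\{n\in\mathbf Z:\ 0\le n<6m,\ \{n\theta\}<\tfrac23\big\},\qquad u_n=y^nx^{-\lfloor n\theta\rfloor}.$$
Consider the matrix with $3m$ columns whose row of index $n\in I$ is
$$\left(\binom n0,\dots,\binom n{2m-1},\ \ \binom n0u_n,\dots,\binom n{m-1}u_n\right).$$

*Step 1: the matrix has rank $3m$.*

Let $I_0=\{n\in I:\{n\theta\}<\frac12\}$, and let $q$ be the reduced denominator of $\theta$. Since $q\mid 6m$, the numbers $\{n\theta\}$ with $0\le n<6m$ take the values $0,\frac1q,\dots,\frac{q-1}q$ equally often. Hence $|I_0|\ge3m$.

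Let $n\in I_0$. Since $0<\theta\le\frac16$, we have $\lfloor(n+1)\theta\rfloor=\lfloor n\theta\rfloor$ and $0<\{(n+1)\theta\}<\frac23$. In particular $n+1\neq 6m$. So $n+1\in I$ and $u_{n+1}=yu_n$.

A linear relation among the columns has the form $P_0(n)=P_1(n)u_n$ for all $n\in I$, where $P_0,P_1\in K[X]$ have degrees less than $2m$ and $m$ respectively. The polynomial
$$P_0(X+1)P_1(X)-y\,P_0(X)P_1(X+1)$$
then vanishes on $I_0$. Its degree is less than $3m$, so it is zero.

If $P_0$ and $P_1$ were both nonzero, this polynomial would have a coefficient equal to $1-y$ times the product of their leading coefficients, which is nonzero. So one of $P_0,P_1$ is zero. The other then vanishes on $I$, so it is zero too. This proves that the columns are independent.

*Step 2: a bound at every place.*

Fix $3m$ rows with nonzero determinant $\Delta$. For a vector $w=(w_n)_{n\in I}$ over $K$, let $\Delta(w)$ be the same determinant with $w_n$ in place of $u_n$.

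Each term in the expansion of $\Delta(w)$ is an integer times a product of $m$ of the $w_n$. The binomial coefficients in row $n$ sum to at most $2\cdot2^n\le2^{6m}$. So the absolute values of these integers sum to at most $(2^{6m})^{3m}$. Therefore
$$|\Delta(w)|_v^{1/m}\le\epsilon_v^{18m}\max_{n\in I}|w_n|_v\quad\text{for all }v.\tag{7}$$
By (4), for $n\in I$,
$$|u_n|_v\le\rho_v^{\,n}|x|_v^{\{n\theta\}}\le U_v:=\rho_v^{6m}\max(1,|x|_v)^{2/3}.\tag{8}$$

*Step 3: a better bound on $V$.*

Put
$$P(X)=\sum_{k=0}^{m-1}\binom Xk(y-1)^k,\qquad w_n=u_n-P(n).$$
For $k<m$, the polynomial $\binom XkP(X)$ has degree less than $2m$. So its column of values is a linear combination of the first $2m$ columns. Hence $\Delta=\Delta(w)$.

Let $n\in I$ and $j=\lfloor n\theta\rfloor$. Expanding both sides of $u_nx^j=y^n$ by the binomial theorem gives
$$w_n=\sum_{k=m}^{n}\binom nk(y-1)^k-\sum_{k=1}^{j}\binom jk\,u_n(x-1)^k,$$
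where empty sums are zero.

Let $v\in V$. In the first sum, (5) gives $|y-1|_v^k\le\rho_v^{6m}\delta_v\le U_v\delta_v$. In the second, (8) gives $|u_n(x-1)^k|_v\le U_v\delta_v$. The binomial coefficients sum to at most $2^n+2^j\le2^{6m}$. Thus
$$|w_n|_v\le\epsilon_v^{6m}U_v\delta_v\quad\text{for }v\in V.\tag{9}$$

*Step 4: the product formula.*

For $v\in V$, combine (7) with (9). For $v\notin V$, where $\delta_v=1$, apply (7) to the vector $(u_n)$ and use (8). In both cases
$$|\Delta|_v^{1/m}\le\epsilon_v^{24m}\,\rho_v^{6m}\,\max(1,|x|_v)^{2/3}\,\delta_v .$$
Since $\Delta\in K^*$, the product formula yields
$$0\le24md\log2+6m\log R+\tfrac23H-G.$$
By (3) we have $G\ge H-2d\log2$. Hence
$$H\le78md\log2+18m\log R<18m\log(32^dR).\qquad∎$$

### Conclusion

Take $m=\lfloor H/(18\log W)\rfloor$, and suppose that $m\ge W^{20}$. Then
$$H/m<18(1+1/m)\log W\le19\log W,$$
so $4^dN_S\,e^{H/m}\le W^{20}\le m$. Lemmas 1 and 2 now give $H<18m\log W\le H$, a contradiction.

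Hence $m<W^{20}$, and so $H<18(W^{20}+1)\log W$. Since $d\log 2\le\log W$ and $W\ge256$,
$$h_K(x)\le h_K(x:1-x:1)\le H+d\log2<19\,W^{20}\log W<W^{21}.$$
This proves Theorem A. ∎

## 3. Proof of Theorem B

The constants $c_1,c_2,c_3\ge 1$ below are effectively computable and depend only on $A$ and $B$. Write
$$f(X)=X^3+AX+B=\prod_{i=1}^3(X-\omega_i),\qquad \Delta_f=\prod_{i<j}(\omega_i-\omega_j)^2\ne0 .$$
The $\omega_i$ are algebraic integers. Let $S'$ consist of $S$ and the primes of $K$ dividing $2\Delta_f$. Then
$$N_{S'}\le|\operatorname{Nm}_{K/\mathbf Q}(2\Delta_f)|\,N_S= c_1^dN_S .$$

Let $Q=(\xi,\eta)\in E(O_{K,S})$. The origin and the points with $\eta=0$ have height bounded in terms of $A$ and $B$, so we may assume $\eta\ne0$. Choose $z_i$ with $z_i^2=\xi-\omega_i$, and put
$$F=K(\omega_1,\omega_2,\omega_3),\qquad L=F(z_1,z_2,z_3).$$
Let $T$ be the set of primes of $L$ above $S'$.

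**The field $L$.** It is the splitting field of $f(\xi-Z^2)$ over $K$, so $L/K$ is Galois. Since $z_1z_2z_3=\pm\eta\in K^*$, any two of the $z_i$ generate $L$ over $F$. So $\ell=[L:K]$ divides $24$.

The extension $F/K$ is unramified outside $S'$. At a prime of $F$ not above $S'$, the three numbers $\xi-\omega_i$ are integral and their differences are units. So at least two of them are units. Thus $L/F$ is generated by square roots of units at that prime. As the residue characteristic is odd, $L/F$ is unramified there. Hence $L/K$ is unramified outside $S'$.

Every ramification index $e$ of $L/K$ divides $24$, and $(e-1)+2\le2e$. So the Dedekind–Hensel bound shows that
$$\mathfrak D\prod_{\mathfrak P\in T}\mathfrak P^2\quad\text{divides}\quad24\prod_{\mathfrak p\in S'}\mathfrak p^2\,O_L .$$
Taking norms gives $D_LN_T^2\le(24^dD_KN_{S'}^2)^\ell$. Therefore
$$W(L,T)=256^{d\ell}\sqrt{D_L}\,N_T\le\big(c_2^d\sqrt{D_K}\,N_S\big)^{24},\qquad c_2=256\sqrt{24}\,c_1.\tag{10}$$

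**Two unit equations.** The $z_i$ are $T$-integers. For $i\ne j$, the product $(z_i-z_j)(z_i+z_j)=\omega_j-\omega_i$ is a $T$-unit, so both factors are $T$-units. Hence
$$\lambda_\pm=\frac{z_1\pm z_2}{z_1-z_3}\qquad\text{and}\qquad1-\lambda_\pm=-\frac{z_3\pm z_2}{z_1-z_3}$$
are $T$-units. Theorem A gives $h(\lambda_\pm)\le h_L(\lambda_\pm)<W(L,T)^{21}$.

Finally,
$$\frac{\lambda_+}{\lambda_-}+\frac{\lambda_-}{\lambda_+}=\frac{2(z_1^2+z_2^2)}{z_1^2-z_2^2}=\frac{4\xi-2\omega_1-2\omega_2}{\omega_2-\omega_1}.$$
Solving for $\xi$ and using (10), we get
$$h(\xi)\le2h(\lambda_+)+2h(\lambda_-)+c_3\le(4+c_3)\big(c_2^d\sqrt{D_K}\,N_S\big)^{504}.$$
This proves Theorem B. ∎

## 4. Proof of Corollary C

**Inequality (1).** Theorem B gives
$$h_x(Q)\le\exp\{d\log c_E+252\log D_K+504\,\Sigma_S\}.$$
We have $d\log c_E\le c_E^{\,d}$ and $\Sigma_S\le d^6(\log^+D_K)^2\,\Sigma_S$. Also
$$\log D_K\le d^6(\log^+D_K)^2\log(d\log^+D_K).$$
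Indeed, both sides vanish when $d=1$, and $d^6\log d\ge1$ when $d\ge2$. So (1) holds with $\alpha_1=c_E$ and $\alpha_2=504$.

**Inequality (2).** Put $r=\operatorname{rad}(a:b:c)$. Apply Theorem A to $x=a/c$ and $1-x=b/c$, with $S$ the set of primes defining $r$. This gives
$$h_K(a:b:c)<\exp\{21r+\tfrac{21}2\log D_K+117d\}.\tag{11}$$
Either $r=0$ or $r\ge\log2$, so $21r\le44r^3$. This proves (2) with the stated constants. ∎

**Remark.** A sentence following [BS1, Theorem 4.2] proposes constants of the shape $\beta_1\ll d^6(\log^+d)(\log^+D_K)^2$ and $\beta_2=C^d$. For $r>0$, inequality (11) gives this as well, with $\beta_1=76\log^+D_K$ and $\beta_2=117^d$. For $r=0$, the constant $\beta_2$ must depend on $D_K$, as the theorem itself allows. To see this, take the roots $x$ of $X(X-1)(X-n)=1$ for $n\in\mathbf Z$. They have degree at most $3$ and unbounded height, and both $x$ and $1-x$ are units.
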